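\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\crn}{\operatorname{cr}}
\newcommand{\pcr}{\operatorname{pcr}}
\newcommand{\acr}{\operatorname{acr}}
\newcommand{\ocr}{\operatorname{ocr}}
\newcommand{\iocr}{\operatorname{iocr}}
\newcommand{\fl}[1]{\left\lfloor \frac{#1}{2} \right\rfloor}

\title{Odd crossing numbers of complete graphs and complete bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the least number of pairs of independent edges that cross an odd number of times in a plane drawing of $K_n$ or $K_{m,n}$. The answers are
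$\frac14\fl{n}\fl{n-1}\fl{n-2}\fl{n-3}$ and $\fl{m}\fl{m-1}\fl{n}\fl{n-1}$.
Thus the formulas of Hill and Zarankiewicz, whose proofs for the ordinary crossing number were announced recently, hold for the independent odd crossing number. They therefore hold for the odd, pair and algebraic crossing numbers as well. The proof describes the crossing parities by a linear system over $\F_2$ for a signed graph, and counts the equations that fail using weights from a field of characteristic two.
\end{abstract}

\section{Introduction}

Parity has been a basic tool in the study of graph drawings since the work of van Kampen \cite{vK} and Hanani \cite{Ha}. For example, a graph is planar as soon as it has a drawing in which any two independent edges cross an even number of times. Tutte \cite{Tu} proposed an algebraic theory of crossing numbers along these lines. This led to the odd crossing number of Pach and T\'oth \cite{PT} and the independent odd crossing number of Sz\'ekely \cite{Sz}. These parameters are different in general. The odd crossing number can be smaller than the crossing number \cite{PSS}, and the independent odd crossing number can be smaller than the odd crossing number \cite{FPSS}. See \cite{Sc} for a survey.

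The two classical test cases are the complete graph $K_n$ and the complete bipartite graph $K_{m,n}$. They have drawings with
$$H(n)=\frac14\fl{n}\fl{n-1}\fl{n-2}\fl{n-3} \quad\text{and}\quad Z(m,n)=\fl{m}\fl{m-1}\fl{n}\fl{n-1}$$
crossings, respectively (see \cite{BK}, \cite{HH}, \cite{Za}). The conjectures of Hill and Zarankiewicz say that no drawing has fewer. For decades only special cases were known, such as Kleitman's theorem \cite{Kl} for $\min(m,n)\le 6$. In September 2026, OpenAI \cite{O1,O2} announced proofs of both conjectures for the ordinary crossing number. A lower bound for that number does not give one for the smaller parity parameters. For these, the closest result we know is due to Balko, Fulek and Kyn\v{c}l \cite{BFK}. They found at least $H(n)$ oddly crossing pairs in every $x$-monotone drawing of $K_n$ in which adjacent edges cross evenly.

A similar parity argument appears in a different subject. Cesarz and Williford \cite{CW} rule out certain double covers of strongly regular graphs by writing a linear system over $\F_2$ for the signs of the edges. They then exhibit a family of equations whose left sides cancel and whose right sides do not. This shows that at least one equation fails. In the analogous system for drawings, we give the equations weights in a field of characteristic two, and obtain enough such families to find exactly how many equations must fail. We use this to show that the independent odd crossing numbers of $K_n$ and $K_{m,n}$ are $H(n)$ and $Z(m,n)$, with no restriction on the drawing (Theorems \ref{bip} and \ref{comp}).

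The use of indeterminates and derivations in characteristic two to prove that a sum is nonzero is due to Papadakis and Petrotou \cite{PP}. We use nothing from \cite{O1,O2}, which we know only through their abstracts. Priority for the ordinary crossing numbers, and for any part of the method that the proofs turn out to share, belongs to those papers. Our contribution is the bound modulo two.

\section{Drawings and Signed Graphs}

All graphs are finite and simple, and an edge is a set of two vertices. Two edges are \textit{independent} if they are disjoint. A \textit{signing} of a graph assigns an element of $\F_2$ to each edge, with $0$ standing for $+$ and $1$ for $-$.

\subsection{A parity condition}

Consider a finite system of equations $\ell_\alpha(\sigma)=\kappa_\alpha$ over $\F_2$, where the $\ell_\alpha$ are linear forms in the signs $\sigma$. The following is a weighted form of Lemma 1 of \cite{CW}.

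\begin{lemma}\label{parity}
Let $F$ be a field of characteristic two, and let $\lambda_\alpha\in F$ satisfy $\sum_\alpha \lambda_\alpha\ell_\alpha=0$. Then for every signing $\sigma$, the sum of $\lambda_\alpha$ over the equations that fail is $\sum_\alpha\lambda_\alpha\kappa_\alpha$.
\end{lemma}

\begin{proof}
The element $\ell_\alpha(\sigma)+\kappa_\alpha$ is $1$ if equation $\alpha$ fails and $0$ otherwise. Multiply by $\lambda_\alpha$ and sum.
\end{proof}

To pass from many such relations to many failing equations, we use the standard bound for self-orthogonal codes.

\begin{lemma}\label{half}
Let $X$ be a finite set, and let $\lambda(x)\in F$ be nonzero for each $x\in X$. Let $C$ be a space of functions $X\to F$ with $\sum_{x\in X}\lambda(x)\varphi(x)\psi(x)=0$ for all $\varphi,\psi\in C$. Then $\dim C\le |X|/2$.
\end{lemma}

\begin{proof}
The bilinear form is nondegenerate and $C\subseteq C^\perp$, so $\dim C\le |X|-\dim C$.
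\end{proof}

\subsection{Crossing numbers}

A \textit{drawing} of a graph $G$ represents the vertices by distinct points of the plane and the edges by arcs joining their ends. As usual, we take the arcs to be polygonal. No arc passes through a vertex, and two arcs have finitely many common interior points, at each of which they cross. Adjacent edges may cross, and two edges may cross many times.

\begin{defn}
The \textit{independent odd crossing number} $\iocr(G)$ is the minimum, over all drawings of $G$, of the number of unordered pairs of independent edges that cross an odd number of times.
\end{defn}

The \textit{odd crossing number} $\ocr(G)$ is defined in the same way, with adjacent pairs counted too. The \textit{pair crossing number} $\pcr(G)$ counts the pairs of edges that cross at all. The \textit{algebraic crossing number} $\acr(G)$ counts each pair with the absolute value of its signed intersection number. The \textit{crossing number} $\crn(G)$ counts each pair with its number of crossings. Clearly
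\begin{equation}\label{chain}
\iocr(G)\le\ocr(G)\le\pcr(G)\le\crn(G) \quad\text{and}\quad \ocr(G)\le\acr(G)\le\crn(G).
\end{equation}
The drawings cited in the introduction give
\begin{equation}\label{upper}
\crn(K_n)\le H(n) \quad\text{and}\quad \crn(K_{m,n})\le Z(m,n).
\end{equation}

\subsection{The pair graph}

Fix a linear order on the vertices of $G$. The \textit{pair graph} $\Gamma(G)$ has the 2-element sets of vertices of $G$ as its vertices. For each edge $e=\{u,v\}$ of $G$ and each vertex $w\notin e$, it has an edge $(e,w)$ joining $\{u,w\}$ to $\{v,w\}$. We write $\sigma_{e,w}$ for the sign of this edge, and we put $\sigma_{e,w}=0$ when $w\in e$.

For any two edges $e,f$ of $G$, possibly adjacent or equal, define
$$\ell_{e,f}(\sigma)=\sum_{w\in f}\sigma_{e,w}+\sum_{w\in e}\sigma_{f,w}, \qquad \kappa(e,f)=\bigl|\{(u,w)\in e\times f: u<w\}\bigr| \bmod 2 .$$
Suppose that $e$ and $f$ are independent. Then the four signs in $\ell_{e,f}$ lie on a 4-cycle of $\Gamma(G)$, which we call the \textit{square} of $\{e,f\}$. Also $\kappa(e,f)=\kappa(f,e)$, and this value is $1$ exactly when the ends of $e$ and $f$ alternate in the order. We say that the square is \textit{violated} if $\ell_{e,f}(\sigma)\neq\kappa(e,f)$.

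\subsection{Example on five vertices}

The pair graph of $K_n$ is the triangular graph $T(n)$. For $n=5$ it has $15$ squares, each of its edges lies in two of them, and five of them have $\kappa=1$. Lemma \ref{parity}, with all weights equal to $1$, shows that every signing violates an odd number of squares. This is van Kampen's proof that $K_5$ is not planar, and it gives the bound $H(5)=1$.

\section{A linear system for drawings}

Given a signing $\sigma$ of $\Gamma(G)$, we put
$$I(e,f)=\ell_{e,f}(\sigma)+\kappa(e,f)\in\F_2$$
for every ordered pair of edges of $G$. We write $X$ for the set of \textit{ordered} pairs $(e,f)$ of independent edges with $I(e,f)=1$. The number of violated squares is then $|X|/2$.

The next theorem goes back to van Kampen \cite{vK} and Tutte \cite{Tu}; see also \cite{Sz}. We include the short proof.

\begin{thm}\label{linsys}
For every drawing of $G$ there is a signing of $\Gamma(G)$ whose violated squares are exactly those of the independent pairs that cross an odd number of times.
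\end{thm}

\begin{proof}
After a piecewise linear homeomorphism of the plane, the vertices lie on a circle in the given order. Let $\bar e$ be the chord with the same ends as $e$. A small perturbation of the edges makes them transverse to the chords and preserves the crossing parities of independent pairs. For $w\notin e$, let $\sigma_{e,w}$ be the winding number about $w$, modulo $2$, of the closed curve formed by $e$ and $\bar e$.

Write $\chi$ for the parity of the number of crossings of two arcs. The number of times an arc crosses a closed curve has the same parity as the sum of the winding numbers about its ends. So for independent $e,f$ we have
$$\chi(e,f)+\chi(\bar e,f)=\sum_{w\in f}\sigma_{e,w}, \qquad \chi(\bar e,f)+\chi(\bar e,\bar f)=\sum_{w\in e}\sigma_{f,w}.$$
Since $\chi(\bar e,\bar f)=\kappa(e,f)$, adding these gives $\chi(e,f)=I(e,f)$.
\end{proof}

The values of $I$ on adjacent pairs are not counted, but they play a central role. A \textit{tournament} on a set $W$ is a function $T(u,v)\in\F_2$, defined for distinct $u,v\in W$, with $T(u,v)+T(v,u)=1$. A \textit{cycle} over a field $F$ of characteristic two is a function $c:E(G)\to F$ with $\sum_{e\ni w}c_e=0$ for every vertex $w$.

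\begin{lemma}\label{props}
Every signing of $\Gamma(G)$ has the following properties.
\begin{enumerate}
\item For each vertex $u$, the function $T(v,v')=I(\{u,v\},\{u,v'\})$ is a tournament on the neighbors of $u$.
\item For any two cycles $c,c'$, we have $\sum_{e,f}I(e,f)c_ec'_f=0$, where the sum is over all ordered pairs of edges.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\ell_{e,f}=\ell_{f,e}$ and $\kappa(e,f)+\kappa(f,e)\equiv 4-|e\cap f| \pmod 2$. This gives the first part.

For the second, we use Lemma \ref{parity} with weights $c_ec'_f$. The coefficient of $\sigma_{e,w}$ in the weighted sum of the forms is $c_e\sum_{f\ni w}c'_f+c'_e\sum_{f\ni w}c_f=0$. The weighted sum of the right sides is $\sum_{u<w}\bigl(\sum_{e\ni u}c_e\bigr)\bigl(\sum_{f\ni w}c'_f\bigr)=0$.
\end{proof}

When the ordinary crossing number is minimized, adjacent edges may be assumed not to cross, and the information at a vertex is a cyclic order. Here the tournament at a vertex can be arbitrary. The next section deals with all tournaments at once.

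\section{Conditions in characteristic two}

From now on $F$ is the field of rational functions over $\F_2$ in independent indeterminates $z_v$, one for each vertex $v$ of $G$. The partial derivatives $\partial/\partial z_v$ are derivations of $F$. Every derivation $D$ of $F$ satisfies $D(gr^2)=D(g)r^2$.

For a set $W$ of at least two vertices and $v\in W$, put
$$\eta^W_v=\prod_{w\in W\setminus\{v\}}\frac{1}{z_v+z_w}.$$
If $h$ is a polynomial over $F$ of degree at most $|W|-2$, then
\begin{equation}\label{lagrange}
\sum_{v\in W}\eta^W_v\,h(z_v)=0 .
\end{equation}
Indeed, the sum is the coefficient of $t^{|W|-1}$ in the Lagrange interpolation formula for $h(t)$.

For the rest of this section $|W|=2b+1$ with $b\ge1$, and we write $\eta_v$ for $\eta^W_v$. The next lemma uses the fact that a derivative in characteristic two has only even powers, as in Goppa's bound for binary codes \cite{Go}.

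\begin{lemma}\label{squares}
Let $r_{uv}\in F$ for $u,v\in W$, and suppose that $\sum_{u,v}\eta_u\eta_v z_u r_{uv}^2=0$. Then
$$M_{pq}:=\sum_{u,v}\eta_u\eta_v z_u^pz_v^q\,r_{uv}=0 \qquad\text{for all } 0\le p,q\le b.$$
\end{lemma}

\begin{proof}
Let $\Pi(t)=\prod_{v\in W}(t+z_v)=\sum_{l=0}^{2b+1}\pi_lt^l$, so that $\pi_{2b+1}=1$. From $\Pi'(z_v)=1/\eta_v$ and $\Pi(z_u)=0$ we get
$$\frac1{\eta_v}=\sum_{q=0}^b\pi_{2q+1}z_v^{2q}, \qquad \frac{z_u}{\eta_u}=\sum_{p=0}^b\pi_{2p+1}z_u^{2p+1}=\sum_{p=0}^b\pi_{2p}z_u^{2p}.$$
Write $\eta_u\eta_vz_u=\eta_u^2\eta_v^2(z_u/\eta_u)(1/\eta_v)$ and substitute. Since squaring is additive, the hypothesis becomes
\begin{equation}\label{expand}
\sum_{p=0}^b\sum_{q=0}^b\pi_{2p}\,\pi_{2q+1}\,M_{pq}^2=0 .
\end{equation}

Applying $\partial/\partial z_v$ to the coefficients of $\Pi(t)$ gives $\Pi(t)/(t+z_v)$. These $2b+1$ polynomials form a basis of the polynomials over $F$ of degree at most $2b$. So for each $l\le 2b$, some $F$-linear combination $D_l$ of the partial derivatives sends $\Pi(t)$ to $t^l$. That is, $D_l\pi_l=1$ and $D_l\pi_j=0$ for $j\ne l$.

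Applying $D_{2p}$ to \eqref{expand} gives $\sum_q\pi_{2q+1}M_{pq}^2=0$. Applying $D_{2q+1}$ to this gives $M_{pq}=0$ for each $q<b$. The only remaining term is $M_{pb}^2$, so it vanishes too.
\end{proof}

Let $\cQ_d$ be the space of polynomials in $F[t,t']$ of degree at most $d$ in each variable. For a tournament $T$ on $W$ and $P,Q\in F[t,t']$, define
$$B_T(P,Q)=\sum_{u\ne v}T(u,v)\,\eta_u\eta_v(z_u+z_v)\,P(z_u,z_v)\,Q(z_u,z_v).$$

\begin{thm}\label{tour}
For every tournament $T$ on $W$, the bilinear form $B_T$ is nondegenerate on $\cQ_{b-1}$.
\end{thm}

\begin{proof}
Suppose not. Choose a nonzero $P\in\cQ_{b-1}$ of least total degree such that $B_T(P,Q)=0$ for all $Q\in\cQ_{b-1}$.

First take $Q(t,t')=P(t',t)$. The product $PQ$ is symmetric, so each unordered pair $\{u,v\}$ contributes the same term whichever way $T$ orients it. Splitting the factor $z_u+z_v$ between the two orders, we obtain
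$$0=B_T(P,Q)=\sum_{u\ne v}\eta_u\eta_vz_u\,P(z_u,z_v)P(z_v,z_u).$$
For fixed $u$, the polynomial $P(z_u,t)P(t,z_u)$ has degree at most $2b-2$. By \eqref{lagrange}, the sum would therefore also be zero with the terms $u=v$ included. Hence
$$\sum_{u\in W}z_u\bigl(\eta_uP(z_u,z_u)\bigr)^2=0 .$$
Applying $\partial/\partial z_u$ gives $P(z_u,z_u)=0$ for every $u\in W$. The polynomial $P(t,t)$ has degree at most $2b-2$, so it is zero. Thus $P=(t+t')P_1$ with $P_1\neq0$. In particular $b\ge2$ and $P_1\in\cQ_{b-2}$.

Now take $Q=tP_1$, which lies in $\cQ_{b-1}$. Put $r_{uu}=0$, and put $r_{uv}=T(u,v)(z_u+z_v)P_1(z_u,z_v)$ for $u\ne v$. As $T(u,v)^2=T(u,v)$, we have
$$0=B_T(P,tP_1)=\sum_{u,v}\eta_u\eta_vz_ur_{uv}^2 .$$
By Lemma \ref{squares}, $B_T(P_1,t^pt'^q)=M_{pq}=0$ for all $0\le p,q\le b$. So $P_1$ is also orthogonal to $\cQ_{b-1}$, contrary to the choice of $P$.
\end{proof}

We now treat the two families of graphs. In each case we take a space of polynomials whose dimension is the desired bound, and evaluate it on $X$. Lemma \ref{half} bounds the dimension of the image, and Theorem \ref{tour} shows that the kernel is zero.

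\section{The case $G=K_{m,n}$}

\begin{thm}\label{bip}
Every signing of $\Gamma(K_{m,n})$ violates at least $Z(m,n)$ squares. Consequently $\iocr(K_{m,n})=Z(m,n)$ for all $m,n\ge1$.
\end{thm}

\begin{proof}
The second statement follows from the first by Theorem \ref{linsys}, \eqref{chain} and \eqref{upper}. The first is trivial if $\min(m,n)\le2$. Suppose to begin with that $m=2a+1$ and $n=2b+1$ with $a,b\ge1$, so that $Z(m,n)=a^2b^2$.

Let $U$ and $V$ be the two parts, with $|U|=m$. We write edges as $uv$ with $u\in U$ and $v\in V$, and put $\omega_{uv}=\eta^U_u\eta^V_v$. For $\Phi\in F[s,t,s',t']$, $e=uv$ and $f=u'v'$, we write $\Phi(e,f)=\Phi(z_u,z_v,z_{u'},z_{v'})$.

By \eqref{lagrange}, the function $uv\mapsto\omega_{uv}z_u^iz_v^j$ is a cycle whenever $0\le i\le 2a-1$ and $0\le j\le 2b-1$. So Lemma \ref{props} gives
\begin{equation}\label{bipsum}
\sum_{e,f}I(e,f)\,\omega_e\omega_f\,\Phi(e,f)=0
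\end{equation}
for every $\Phi$ of degree at most $2a-1$ in each of $s,s'$ and at most $2b-1$ in each of $t,t'$.

Let $\cP$ be the space of polynomials of degree at most $a-1$ in each of $s,s'$ and at most $b-1$ in each of $t,t'$. Its dimension is $a^2b^2$. Let $R=(s+s')(t+t')$, and note that $R(e,f)\ne0$ exactly when $e$ and $f$ are independent. For $P,P'\in\cP$ we may take $\Phi=RPP'$ in \eqref{bipsum}, which gives
$$\sum_{(e,f)\in X}\omega_e\omega_fR(e,f)\,P(e,f)P'(e,f)=0 .$$
By Lemma \ref{half}, the restrictions to $X$ of the members of $\cP$ form a space of dimension at most $|X|/2$. It remains to show that no nonzero member of $\cP$ vanishes on $X$.

Suppose that one does, and choose such a $P$ of least total degree. Then $s+s'$ does not divide $P$, for the quotient would also vanish on $X$. So $P(s,t,s,t')\ne0$. This polynomial has degree at most $2a-2$ in $s$. Hence there is a vertex $u\in U$ for which
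$$P_u(t,t')=P(z_u,t,z_u,t')$$
is a nonzero member of $\cQ_{b-1}$.

Split $U\setminus\{u\}$ into two sets $S,S'$ of size $a$, and put
$$L(s,s')=\prod_{w\in S}(s+z_w)\prod_{w\in S'}(s'+z_w).$$
For $w\in U$, the value $L(z_w,z_w)$ is nonzero exactly when $w=u$. Given $Q\in\cQ_{b-1}$, the polynomial
$$\Phi=P\cdot L(s,s')\cdot(t+t')\,Q(t,t')$$
meets the degree bounds for \eqref{bipsum}. The independent pairs contribute nothing, since on each of them $I$ or $P$ is zero. The pairs sharing a vertex of $V$, including those with $e=f$, contribute nothing because of the factor $t+t'$. The pairs sharing a vertex of $U\setminus\{u\}$ contribute nothing because of $L$. Only the pairs $(uv,uv')$ with $v\ne v'$ are left, and \eqref{bipsum} reads
$$(\eta^U_u)^2\,L(z_u,z_u)\,B_T(P_u,Q)=0 .$$
Here $T(v,v')=I(uv,uv')$, which is a tournament on $V$ by Lemma \ref{props}. As $Q$ was arbitrary, this contradicts Theorem \ref{tour}. Thus $|X|/2\ge a^2b^2$.

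Now let $m\ge4$ be even, and suppose the bound holds for $K_{m-1,n}$. Deleting a vertex of $U$, and restricting the order and the signing, leaves at least $Z(m-1,n)$ violated squares. Each violated square survives exactly $m-2$ of these $m$ deletions. So the number of violated squares is at least $\frac{m}{m-2}Z(m-1,n)=Z(m,n)$. This settles the case of odd $n$. The same argument applied to $V$ then settles the case of even $n$.
\end{proof}

\section{The case $G=K_n$}

For the complete graph the two ends of an edge play the same role, so we use symmetric polynomials. Let $\cS_d$ be the space of symmetric polynomials in $F[s,t]$ of degree at most $d$ in each variable. Its dimension is $\binom{d+2}{2}$.

We identify $\cS_d\otimes\cS_d$ with the space of polynomials in $F[s,t,s',t']$ that have degree at most $d$ in each variable, are symmetric in $s,t$, and are symmetric in $s',t'$. For such a polynomial $\Phi$, and edges $e=\{u,v\}$ and $f=\{u',v'\}$, the value $\Phi(e,f)=\Phi(z_u,z_v,z_{u'},z_{v'})$ is well-defined.

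\begin{thm}\label{comp}
Every signing of $\Gamma(K_n)$ violates at least $H(n)$ squares. Consequently $\iocr(K_n)=H(n)$ for all $n\ge1$.
\end{thm}

\begin{proof}
As before, it is enough to prove the first statement, which is trivial for $n\le4$. Suppose to begin with that $n=2k+1$ with $k\ge2$, so that $H(n)=\binom k2^2$.

Let $V$ be the vertex set, and put $\omega_e=\eta^V_u\eta^V_v(z_u+z_v)$ for $e=\{u,v\}$. For $h\in\cS_{2k-2}$, the function $e\mapsto\omega_eh(z_u,z_v)$ is a cycle. This follows from \eqref{lagrange}, because $(z_u+t)h(z_u,t)$ has degree at most $n-2$ and vanishes at $t=z_u$. So Lemma \ref{props} gives
\begin{equation}\label{compsum}
\sum_{e,f}I(e,f)\,\omega_e\omega_f\,\Phi(e,f)=0 \qquad\text{for all } \Phi\in\cS_{2k-2}\otimes\cS_{2k-2}.
\end{equation}

Let $\cP=\cS_{k-2}\otimes\cS_{k-2}$, which has dimension $\binom k2^2$, and let
$$R=(s+s')(s+t')(t+s')(t+t')\in\cS_2\otimes\cS_2 .$$
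Again $R(e,f)\ne0$ exactly when $e$ and $f$ are independent. Take $\Phi=RPP'$ in \eqref{compsum}, with $P,P'\in\cP$. Lemma \ref{half} shows that the restrictions to $X$ of the members of $\cP$ form a space of dimension at most $|X|/2$. It remains to show that no nonzero member of $\cP$ vanishes on $X$.

Suppose that one does, and choose such a $P$ of least total degree. If $s+s'$ divided $P$, then by symmetry all four factors of $R$ would divide $P$, and $P/R$ would be a member of $\cP$ vanishing on $X$. So $P(s,t,s,t')\ne0$. This polynomial has degree at most $2k-4$ in $s$. Hence there is a vertex $u$ for which
$$P_u(t,t')=P(z_u,t,z_u,t')$$
is a nonzero member of $\cQ_{k-2}$.

We next construct multipliers that isolate the edges at $u$. Split $V\setminus\{u\}$ into two sets $S,S'$ of size $k$. For $i\in S$, $j\in S'$ and any vertex $w$, put
$$A_i(t)=\prod_{x\in S\setminus\{i\}}(t+z_x), \qquad C_j(t)=\prod_{x\in S'\setminus\{j\}}(t+z_x), \qquad g_w(s,t)=(s+z_w)(t+z_w).$$
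Now define
$$L_{ij}=A_i(s)A_i(t)\,C_j(s')C_j(t')\,\bigl[g_i(s,t)g_j(s',t')+g_j(s,t)g_i(s',t')\bigr]\in\cS_k\otimes\cS_k .$$
If $e$ and $f$ share a vertex $w\ne u$, then $L_{ij}(e,f)=0$. Indeed, a factor $A_i$ vanishes if $w\in S\setminus\{i\}$, a factor $C_j$ vanishes if $w\in S'\setminus\{j\}$, and both terms of the bracket vanish if $w\in\{i,j\}$. This covers in particular all pairs with $e=f$.

On the other hand, let $e=\{u,v\}$ and $f=\{u,v'\}$. From the identity
$$(z_v+z_i)(z_{v'}+z_j)+(z_v+z_j)(z_{v'}+z_i)=(z_i+z_j)(z_v+z_{v'})$$
we obtain
$$L_{ij}(e,f)=\gamma_{ij}\,(z_v+z_{v'})\,A_i(z_v)C_j(z_{v'}),$$
where $\gamma_{ij}=A_i(z_u)C_j(z_u)(z_u+z_i)(z_u+z_j)(z_i+z_j)$ is nonzero and does not depend on $v,v'$.

Take $\Phi=PL_{ij}$ in \eqref{compsum}. The independent pairs contribute nothing, since $P$ vanishes on $X$. Let $T(v,v')=I(\{u,v\},\{u,v'\})$, a tournament on $V\setminus\{u\}$ by Lemma \ref{props}. After dividing by $(\eta^V_u)^2\gamma_{ij}$, we find that
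\begin{equation}\label{local}
\sum_{\substack{v,v'\in V\setminus\{u\}\\ v\ne v'}}T(v,v')\,\eta^V_v(z_v+z_u)\,\eta^V_{v'}(z_{v'}+z_u)\,(z_v+z_{v'})\,P_u(z_v,z_{v'})\,Q(z_v,z_{v'})=0
\end{equation}
for $Q=A_i(t)C_j(t')$. Up to scalars, the $A_i$ and the $C_j$ are two Lagrange bases of the polynomials of degree at most $k-1$. So \eqref{local} holds for every $Q\in\cQ_{k-1}$.

Fix a vertex $w\ne u$, and let $W=V\setminus\{u,w\}$, so that $|W|=2(k-1)+1$. In \eqref{local}, take $Q=(t+z_w)(t'+z_w)Q_1$ with $Q_1\in\cQ_{k-2}$. The terms with $v=w$ or $v'=w$ vanish. For $v\in W$ we have $\eta^V_v(z_v+z_u)(z_v+z_w)=\eta^W_v$. Thus \eqref{local} says that $B_T(P_u,Q_1)=0$ for all $Q_1\in\cQ_{k-2}$, where $T$ is restricted to $W$. This contradicts Theorem \ref{tour} with $b=k-1$. Hence $|X|/2\ge\binom k2^2$.

Finally, let $n\ge6$ be even. Deleting a vertex leaves at least $H(n-1)$ violated squares, and each violated square survives exactly $n-4$ of the $n$ deletions. So the number of violated squares is at least $\frac{n}{n-4}H(n-1)=H(n)$.
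\end{proof}

Combining Theorems \ref{bip} and \ref{comp} with \eqref{chain} and \eqref{upper} determines the remaining parameters.

\begin{cor}
Let $G$ be $K_n$ or $K_{m,n}$. Then
$$\iocr(G)=\ocr(G)=\pcr(G)=\acr(G)=\crn(G),$$
and the common value is $H(n)$ or $Z(m,n)$, respectively.
\end{cor}

\section{Open Problems}

We close with three questions that we have not been able to answer.

\begin{itemize}

\item By Corollary 2 of \cite{CW} and its proof, every signing of the $3\times3$ grid graph has a chordless 4-cycle with an even number of minus signs. Does every signing of the $m\times n$ grid graph have at least $Z(m,n)$ such cycles?

\item Does $\iocr(G)=\crn(G)$ hold for every complete multipartite graph $G$?

\item For a generic map of the $d$-skeleton of a simplex to $\mathbb{R}^{2d}$, what is the least number of pairs of disjoint $d$-faces whose images meet an odd number of times? Theorem \ref{comp} is the case $d=1$.

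\end{itemize}

\end{document}
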